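\documentclass[11pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\setlist{topsep=2pt,itemsep=0pt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bs}{\mathbin{\natural}}

\begin{document}

\begin{center}
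\Large\textbf{Fusion Categories from Unitary Mapping Class Group}\\[0.5ex]
\textbf{Representations of Exponential Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent\textbf{Abstract.}
The state spaces of a unitary three-dimensional topological field theory are unitary representations of mapping class groups whose dimension is at most exponential in the genus. We prove a converse in which no field theory is assumed. Let $V$ be any unitary representation of the genus $g$ mapping class group of dimension at most $C^g$, where $g$ is large in terms of $C$. We show that every irreducible constituent of the restriction of $V$ to a subsurface of genus at most $g/12$ comes from a unitary braided fusion category, taken from a finite list that depends only on $C$. In particular, each such constituent extends to all genera, and its character is a summand of an invariant of closed contact 3-manifolds. As a consequence, the representations that come from braided fusion categories are characterized by growth alone. The main step is the construction of a vacuum sector, which in a field theory would be supplied by the axioms.
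\end{abstract}

\tableofcontents

\section{Introduction and summary}

A recurring theme in three-dimensional topological field theory is that the geometric axioms force the existence of a tensor category. The value of an extended theory on the circle is a sum of modular categories \cite{BDSV}, and the theory is the associated Reshetikhin-Turaev theory \cite{Lim}. Schweigert and Woike \cite{SW} extract a $G$-multimodular category from an extended $G$-equivariant theory and show that this is compatible with orbifoldization. In these results the input is a whole field theory, with its gluing laws in all genera.

It is natural to ask how much of this input is needed. The least that a unitary theory leaves behind is one unitary representation of one mapping class group. For Reshetikhin-Turaev theories its dimension is at most exponential in the genus, and the sum over twisted sectors in an orbifold construction preserves this property. In this paper we show that \emph{exponential dimension in a single large genus already forces a braided fusion category}.

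Representations of mapping class groups have so far been classified in much smaller dimensions. After the work of Franks and Handel \cite{FH} and Korkmaz \cite{Kor}, the classification was extended to dimension $3g-3$ in \cite{KSZZ}. Irreducible representations of polynomial dimension factor through the symplectic group in large genus \cite[Corollary~5.5]{Dim}. Non-trivial unitary representations only begin in exponential dimension \cite[Corollary~6.3]{Bre}, and we know of no structure theorem in that range. On the field-theoretic side, the closest results known to us are those of Funar \cite{Fun}, who starts from a compatible system of representations in all genera with distinguished vectors, and of McNamara and Wang \cite{MW}, who start from a reflection positive partition function.

To state our result, denote by $\Sigma_n$ the surface of genus $n$ with one boundary component and by $\Gamma_n$ its mapping class group. Under boundary connected sum $\bs$, the groups $\Gamma_n$ form a braided monoidal groupoid, see e.g.\ \cite{RW}. Its braiding is generated by the exchange $\sigma\in\Gamma_2$ of two handles.

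\begin{definition}[Fusion model]
A \emph{fusion model} is a unitary braided monoidal functor from this groupoid to a unitary braided fusion category $\cB$. Explicitly, it consists of an object $H\neq0$ of $\cB$ and homomorphisms $\rho_n$ from $\Gamma_n$ to the unitary group of $\End(H^{\otimes n})$ such that
\[
\rho_{n+m}(f\bs f')=\rho_n(f)\otimes\rho_m(f')\qquad\text{and}\qquad\rho_2(\sigma)=c_{H,H}\ .
\]
A representation of $\Gamma_n$ \emph{occurs in the model} if it is a subrepresentation of $\Hom(Y,H^{\otimes n})$ for some object $Y$.
\end{definition}

The basic example is an anomaly-free unitary modular category with $H=\bigoplus_X X\otimes X^*$, where $X$ runs over the simple objects \cite{Lyu,Ker}. The spaces $\Hom(Y,H^{\otimes n})$ are then the Reshetikhin-Turaev state spaces. We write $d(Y)$ for the quantum dimension of $Y$. Our main result is the following:
\\[2ex]
\noindent\textbf{Theorem~\ref{thmmain}.} {\itshape For every $C>1$ there are numbers $g_0$ and $D$ and a finite list of unitary braided fusion categories with the following property. Let $V$ be a unitary representation of $\Gamma_g$ with $g\ge g_0$ and $\dim V\le C^g$, and let $n\le g/12$. Then every irreducible constituent of $V|_{\Gamma_n}$ occurs in a fusion model whose category is on the list and which has $d(H)\le D$.}
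\\[2ex]
The statement is exact, and it covers all constituents, however small a part of $V$ they occupy. Closed and once-punctured surfaces are included by pullback. The proof has four steps:

\begin{enumerate}[label=(\arabic*)]
\item We cut the surface along a curve and call a vector a \emph{vacuum vector} if it is invariant under pushing one of the two new boundary circles around the surface. In Section~\ref{secvac} we show that in \emph{every} unitary representation of large genus, the proportion of vacuum vectors is close to a single character value $z(V)$.
\item An entropy argument bounds $z(V)$ from below if the dimension is exponential (Section~\ref{secentropy}).
\item We choose a subsurface and a constituent $W$ of maximal dimension on it. On the $W$-isotypic component the approximate statements of the first step become identities (Section~\ref{secres}). Using vacuum handles as bridges, we then copy $W$ to a disjoint subsurface (Section~\ref{secclone}).
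\item The operators supported on the remaining handles form a truncated braided category, which we complete to a fusion category (Section~\ref{seccat}).
\end{enumerate}

Section~\ref{secappl} contains three applications:
\begin{itemize}
\item An irreducible unitary representation of $\Gamma_n$ occurs in a fusion model if and only if it occurs in unitary representations of exponential dimension in arbitrarily large genus (Corollary~\ref{corchar}).
\item In a unitary representation of $\Gamma_g$ of dimension at most $C^g$ with $g\ge3$, the order of a non-separating Dehn twist is bounded in terms of $C$ (Corollary~\ref{corvafa}).
\item The character of each constituent in the theorem is a summand of an invariant of closed contact 3-manifolds, whose absolute value depends only on the $\mathrm{Spin}^c$ structure (Proposition~\ref{propinv}).
\end{itemize}

Two questions are left open. We do not prove that $V$ itself occurs in a fusion model, that is, that $g/12$ can be replaced by $g$. Nor do we claim that every fusion model is a Reshetikhin-Turaev model.

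Several of our tools have well-known ancestors. Averaging over many disjoint copies of an operator is the method of de Finetti type theorems, as used for braid groups in \cite{GK}. The rank estimate in Lemma~\ref{lemgap} is a variant of Scott's inequality \cite{Sco}. The basic construction, the Temperley-Lieb relations and Markov traces are due to Jones \cite{Jon}, and the comparison of entropy and index to Pimsner and Popa \cite{PP}. Proposition~\ref{propclone} is modelled on quantum teleportation \cite{Tel}.

\subparagraph*{Conventions.}
Surfaces are compact, connected and oriented, and mapping classes fix the boundary pointwise. We refer to \cite{FM} for standard facts, in particular for the change of coordinates principle. For a subsurface $F$ we denote by $\Gamma(F)$ the group of mapping classes supported in $F$. A \emph{block} is a subsurface with one boundary component, and a \emph{handle} is a block of genus one. A \emph{curve} is a non-separating simple closed curve, and $T_c$ is the Dehn twist about $c$. A curve or loop \emph{passes through} a block if it meets the block in a single non-separating arc.

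All representations are finite-dimensional and unitary unless stated otherwise, and group elements are identified with the operators by which they act. We write $\tau$ and $\rk$ for trace and rank, both divided by the dimension, and $\|x\|_2^2=\tau(x^*x)$. By $\Av_F(x)$ we denote the average of the conjugates of $x$ under the closure of $\Gamma(F)$ in the unitary group. The map $\Av_F$ is unital, completely positive and a contraction for $\|\cdot\|_2$. Constants in $O(\cdot)$ are absolute.

\section{Disc pushing and vacuum vectors}\label{secvac}

In this section $V$ is an arbitrary representation of the mapping class group of $\Sigma=\Sigma_g$. Two curves are \emph{independent} if they are disjoint and their union does not separate. All ordered pairs $(x,y)$ of independent curves are equivalent, so
\[
z=z(V):=\tau(T_xT_y^{-1})
\]
is a well-defined real number. If $u_1,\dots,u_l$ are unitaries with $\tau(u_i^{-1}u_j)=z$ for $i\ne j$, then their mean $\mu$ satisfies
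\begin{equation}\label{eqmean}
\|\mu\|_2^2=z+\frac{1-z}{l}\ .
\end{equation}
If $2l$ such unitaries are divided into two halves with means $\mu$ and $\mu'$, then
\begin{equation}\label{eqtwomeans}
\|\mu-\mu'\|_2^2=\frac{2(1-z)}{l}\le\frac4l\ .
\end{equation}

\subsection{Pushing a foot}

Cutting $\Sigma$ along an oriented curve $a$ gives a surface $\Sigma|a$ with two new boundary circles, the \emph{feet} of $a$. The foot $a_+$ bounds the left side of $a$, and $a_-$ bounds the right side.

\begin{definition}[Vacuum projection]
Let $F\subset\Sigma|a$ be a subsurface having $a_+$ as a boundary component, and let $\widehat F$ be obtained by capping $a_+$ with a disc. We denote by $K(F)\subset\Gamma(F)$ the image of the kernel of $\Mod(F)\to\Mod(\widehat F)$, and by $q_F$ the orthogonal projection onto the $K(F)$-invariant vectors. For $F=\Sigma|a$ we write $K_a$ and $p_a$, and we call $p_a$ the \emph{vacuum projection} of $a$.
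\end{definition}

We have $fp_af^{-1}=p_{f(a)}$ for every mapping class $f$. By the Birman exact sequence, $K(F)$ consists of the pushes of the disc along framed loops in $\widehat F$. A change of framing multiplies a push by a power of $T_a$. For a non-separating simple loop $\gamma$ based at the disc, the push with the tangential framing is
\[
P(\gamma)=T_{\gamma'}T_{\gamma''}^{-1}\ ,
\]
where $\gamma'$, $\gamma''$ and $a_+$ bound a pair of pants around $\gamma$. The curves $\gamma'$ and $\gamma''$ are independent in $\Sigma$, so $\tau(P(\gamma))=z$. All the $P(\gamma)$ with $\gamma$ non-separating in $\widehat F$ are conjugate in $\Gamma(F)$. We will use three further facts.

\begin{enumerate}[label=(P\arabic*)]
\item Two simple loops \emph{cross} if they meet only at the base point and are transverse there. Crossing loops $\alpha$ and $\beta$ fill a one-holed torus. For its flat framing, all non-separating simple loops have winding number zero. Hence $P$ is the restriction to primitive elements of a homomorphism defined on the free group on $\alpha$ and $\beta$. In particular, $P(\alpha)^mP(\beta)$ is of the form $P(\gamma)$ for all $m\in\mathbb Z$.
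\item If $F$ has genus at least two, the lantern relation expresses $T_a$ as a product of three elements $P(\gamma)$.
\item Let $a_1,\dots,a_m$ be disjoint oriented curves with connected complement. Suppose that two embedded graphs avoid the $a_i$ and that, after capping all $a_{i,+}$, they are isotopic and have connected complement. Then an element of the group generated by the $K_{a_i}$ carries one graph to the other. Indeed, extend the isotopy to the capped surface and then move the discs back within the complement of the second graph. The result is a pure framed braid of the discs, hence a product of pushes of single discs.
\end{enumerate}

A \emph{crossing family} is a family of pairwise crossing loops. By (P1), the formulae \eqref{eqmean} and \eqref{eqtwomeans} apply to its pushes. If $\gamma$ passes through a block $R$ of genus $l$, then the $\Gamma(R)$-orbit of $\gamma$ contains a crossing family of size $l$. To see this, take $l$ parallel copies of $\gamma$ outside $R$ and reconnect them inside $R$. This is possible because every pairing of $2l$ points on $\partial R$ is realized by disjoint arcs with connected complement.

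A \emph{tethered block} $(t,R)$ for $a$ is a block $R\subset\Sigma|a$ together with an arc $t$ from $a_+$ to $\partial R$. We identify it with a regular neighborhood of $a_+\cup t\cup R$. The mean $\mu$ of the pushes along a crossing family in $(t,R)$ satisfies $\mu\,q_{(t,R)}=q_{(t,R)}$. If $R$ has genus $l$, then \eqref{eqmean} gives
\begin{equation}\label{equpper}
\tau(p_a)\le\tau(q_{(t,R)})\le z+\frac2l\ .
\end{equation}
Our aim is a matching lower bound.

\subsection{A gap for the trace of a push}

\begin{lemma}\label{lemgap}
Let $F\subset\Sigma|a$ have genus $n\ge2$ and one or two boundary components besides $a_+$. In an irreducible representation of $\Gamma(F)$ on which $K(F)$ acts non-trivially, we have
\[
1-\tau(P(\gamma))\ge\frac1{48+32\log n}\ .
\]
\end{lemma}

\begin{proof}
The number $\tau(P(\gamma))$ is real because $P(\gamma)^{-1}=P(\gamma^{-1})$. Put $\delta=1-\tau(P(\gamma))$ and $\varepsilon=\rk(P(\gamma)-1)$. For crossing loops $\alpha$ and $\beta$, (P1) gives
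\[
\|P(\alpha)^m-1\|_2\le\|P(\alpha)^mP(\beta)-1\|_2+\|P(\beta)-1\|_2=2\sqrt{2\delta}\ .
\]
The Ces\`aro mean over $m$ of the square of the left hand side is $2\varepsilon$. Hence $\varepsilon\le4\delta$, and it remains to bound $\varepsilon$ from below.

Let $\alpha_1,\beta_1,\dots,\alpha_n,\beta_n$ be the standard loops in $n$ handles of $F$, arranged so that each product $\alpha_1\cdots\alpha_j$ is simple. Put $P_i=P(\alpha_i)$ and $I_i=\im(P_i-1)$, and let $r_j$ be the normalized dimension of $I_1+\dots+I_j$. Fix $j$. The element $Q=P_1\cdots P_j$ is of the form $P(\gamma)T_a^m$, so $\rk(Q-1)\le4\varepsilon$ by (P2).

For $i\le j$ let $Y_i$ be the orthogonal complement of $\sum_{l\le j,\,l\ne i}I_l$ in $\sum_{l\le j}I_l$. Any $j-1$ of the loops are equivalent under $\Gamma(F)$ to the first $j-1$, so $Y_i$ has normalized dimension $r_j-r_{j-1}$. By unitarity, $Y_i$ is fixed by $P_l$ for all $l\le j$ with $l\ne i$. We claim that the map
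\[
Y_1\oplus\dots\oplus Y_j\longrightarrow\im(Q-1)\ ,\qquad(y_l)\longmapsto(Q-1)\sum_ly_l=\sum_lP_1\cdots P_{l-1}(P_l-1)y_l
\]
is injective. Suppose that $(y_l)$ is a non-zero element of the kernel, and let $i$ be the largest index with $y_i\ne0$. The inner product of the sum with $y_i$ is $\langle(P_i-1)y_i,y_i\rangle$, so $P_iy_i=y_i$. Then $y_i$ is orthogonal to all of $I_1,\dots,I_j$ and hence zero, a contradiction.

It follows that $j(r_j-r_{j-1})\le4\varepsilon$, and therefore $r_n\le4\varepsilon(1+\log n)$. The same bound holds for the $\beta_i$. The group $K(F)$ is generated by the pushes along the $\alpha_i$ and $\beta_i$, by $T_a$, and by at most one further $P(\gamma)$. It is normal in $\Gamma(F)$, so it has no non-zero invariant vector. Thus $1\le8\varepsilon(1+\log n)+4\varepsilon$, which proves the assertion.
\end{proof}

\subsection{The size of the vacuum}

For a tethered block we put $m(t,R):=\Av_RP(\gamma)$, where $\gamma$ runs along $t$, passes through $R$ and returns along $t$. The two orientations of $\gamma$ give adjoint operators, and either may be used in the next lemma.

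\begin{lemma}\label{lemav}
Let $(t,R)$ be a tethered block of genus at least $n$, and put $m=m(t,R)$.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item If $(t',R')$ is a disjoint tethered block of genus at least $n$ for the same foot, then $\|m-m(t',R')\|_2=O(n^{-1/2})$.
\item If $\delta$ is a non-separating simple loop disjoint from $t\cup R$, then $\|P(\delta)m-m\|_2=O(n^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $n\ge8$. Put $l=2\lfloor n/8\rfloor$. At the base point, a crossing family $\cC$ of size $l$ has two groups of half-edges, each in the order $1,\dots,l$. As $l$ is even, $\cC$ fills a block of genus $l/2$.

(a) Consider the one-vertex ribbon graph formed by three such families, with the groups of half-edges in the cyclic order
\[
\cC\quad\cC''\quad\cC\quad\cC'\quad\cC''\quad\cC'\ .
\]
It has at most $n$ edges, so it embeds in the capped surface with connected complement. The families $\cC$ and $\cC'$ fill two disjoint tethered blocks. By change of coordinates we may assume that these lie in $(t,R)$ and $(t',R')$, and we orient their loops like those defining $m$ and $m(t',R')$. Let $\mu,\mu',\mu''$ be the three means of pushes. Both $\cC\cup\cC''$ and $\cC'\cup\cC''$ are crossing families, so $\|\mu-\mu'\|_2\le4/\sqrt l$ by \eqref{eqtwomeans}. Now apply $\Av_R\Av_{R'}$.

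(b) We repeat this construction with the single loop $\delta$ in place of $\cC'$. One of the two curves $\delta',\delta''$ is disjoint from $t$; call it $x$. Then $T_x$ commutes with $\mu$. Each loop $\beta\in\cC''$ meets $x$ once, next to the base point, so $T_x$ multiplies $\beta$ by $\delta^{\pm1}$ at one of its ends. We orient the loops of $\cC''$ so that, by (P1),
\[
T_xP(\beta)T_x^{-1}=P(\delta)^{\pm1}P(\beta)
\]
with the same sign for all $\beta$. Then $P(\delta)^{\pm1}\mu''=T_x\mu''T_x^{-1}$. Since $\|\mu-\mu''\|_2\le2/\sqrt l$, we obtain $\|P(\delta)\mu-\mu\|_2\le4/\sqrt l$. Now apply $\Av_R$.
\end{proof}

The range of $m$ is thus almost invariant under single pushes. To obtain vectors that are exactly invariant under all pushes, we will replace $m$ by an operator supported on the other side of $a$ and apply Lemma~\ref{lemgap}.

\begin{theorem}\label{thmvac}
There is a sequence $\varepsilon_g\to0$ such that the following holds for every representation $V$ of $\Gamma_g$, every oriented curve $a$ and every block $R\subset\Sigma|a$ of genus at least $g/4$:
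\begin{enumerate}[label={\normalfont(\alph*)}]
\item $|\tau(p_a)-z(V)|\le\varepsilon_g$,
\item $\tau(q_{(t,R)}-p_a)\le\varepsilon_g$ for every tether $t$,
\item $\|\Av_RP(\gamma)-p_a\|_2\le\varepsilon_g$ for every simple loop $\gamma$ at $a_+$ that passes through $R$.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to prove $\tau(p_a)\ge z-o(1)$ uniformly in $V$. Indeed, (a) and (b) then follow from \eqref{equpper}. For (c), we have $\|\Av_RP(\gamma)-p_a\|_2^2=\|\Av_RP(\gamma)\|_2^2-\tau(p_a)$. The first term is at most $z+8/g$, because $\Av_RP(\gamma)=\Av_R\mu$ for the mean $\mu$ over a crossing family in the orbit of $\gamma$.

Put $n=\lfloor g/4\rfloor$ and $j=\lfloor\sqrt n\rfloor-1$. We call $F\subset\Sigma|a$ \emph{large} if it is the complement of a regular neighborhood of the union of $a_-$, a block of genus $n$, and an arc joining them. All pairs $(a,F)$ with $F$ large are equivalent, so $\tau(q_F)$ is the same for all of them. In this proof $u\approx v$ means $\|u-v\|_2=O(j^{-1/2})$.

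\emph{Step 1.} Let $F$ be large and let $(t_a,R_a)\subset F$ be a tethered block of genus $j$. Let $x$ be an oriented curve that is non-separating in the complement of $F$ in $\Sigma|a$. Suppose that this complement also contains a tethered block $(t_x,R_x)$ for $x$ and a block $B$ disjoint from $x\cup t_x\cup R_x$, both of genus $j$. Write
\[
m_a=m(t_a,R_a)=\Av_{R_a}(T_{\gamma'}T_{\gamma''}^{-1})\ ,\qquad m_x=m(t_x,R_x)\ ,
\]
where $\gamma'\subset R_a$ and $\gamma''$ is the band sum of $\gamma'$ and $a$ along $t_a$. We claim that
\begin{equation}\label{eqstep}
\|(1-q_F)\,m_am_x\|_2^2=O\Bigl(\frac{\log g}{j}\Bigr)\ .
\end{equation}

Join $a_-$ to $x_+$ by an arc avoiding $F$, $t_x$, $R_x$ and $B$. A neighborhood of the arc and the two feet is a pair of pants $\Pi$. Let $a'$ be its third boundary curve, oriented so that $\Pi$ lies on its left. There are two disjoint tethers for $a'$. The first, $t'$, runs through $\Pi$, crosses $a$ and follows $t_a$ to $R_a$. The second, $t''$, runs through $\Pi$, crosses $x$ and continues to $B$ outside $F$.

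Let $u$ be the band sum of $\gamma'$ and $a'$ along $t'$, and write
\[
T_{\gamma'}T_{\gamma''}^{-1}=(T_{\gamma'}T_u^{-1})(T_uT_{\gamma''}^{-1})\ .
\]
The first factor is a push of $a'_+$, and its average over $\Gamma(R_a)$ is $m(t',R_a)$. The curves $u$ and $\gamma''$ bound a pair of pants with $x_+$, which $t_x$ meets in a single arc from $x_+$ to $u$. So the second factor is a push of $x_+$ along a loop disjoint from $t_x\cup R_x$, and so are its $\Gamma(R_a)$-conjugates. Lemma~\ref{lemav}~(b) for $x$ and Lemma~\ref{lemav}~(a) for $a'$ now give
\[
m_am_x\approx m(t',R_a)\,m_x\approx m(t'',B)\,m_x=:y\ .
\]

The operator $y$ is supported outside $F$, so it commutes with $\Gamma(F)$. Choose a non-separating simple loop $\delta$ in $\widehat F$ disjoint from $t_a\cup R_a$. Since $P(\delta)m_a\approx m_a$, we have $P(\delta)y\approx y$. On each irreducible $\Gamma(F)$-subrepresentation, $\Av_FP(\delta)$ is the scalar given by the normalized trace of $P(\delta)$ there. Hence Lemma~\ref{lemgap} yields
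\[
\frac{\|(1-q_F)y\|_2^2}{48+32\log g}\le\tau\bigl(y^*(1-\Av_FP(\delta))y\bigr)=\tfrac12\|P(\delta)y-y\|_2^2=O(1/j)\ .
\]
This proves \eqref{eqstep}.

\emph{Step 2.} We show that $\tau(q_F)=z+o(1)$ for large $F$. Choose a block $\Sigma'$ of genus $n+j+1$. It contains $j$ disjoint handles with oriented curves $x_1,\dots,x_j$, disjoint tethered blocks $(t_i,R_i)$ of genus $j$ for them, and one more block $B$ of genus $j$. Join $x_{i,+}$ to $\partial\Sigma'$ by an arc avoiding all of these curves, tethers and blocks of genus $j$. Let $F_i$ be the union of $\Sigma\setminus\Sigma'$ with a neighborhood of this arc and of $x_{i,+}\cup t_i\cup R_i$. It is large for $x_i$. Put
\[
m_i=m(t_i,R_i)\ ,\qquad f_i=m_i-q_{F_i}=(1-q_{F_i})m_i\ .
\]
Then $\tau(f_i)=z-\tau(q_F)$ and $\|f_i\|_2\le1$. For $i\neq l$ we have $f_if_l^*=(1-q_{F_i})m_im_l^*(1-q_{F_l})$, so $\tau(f_if_l^*)=o(1)$ by \eqref{eqstep}. Therefore
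\[
|z-\tau(q_F)|^2\le\Bigl\|\frac1j\sum_if_i\Bigr\|_2^2\le\frac1j+o(1)\ .
\]

\emph{Step 3.} Choose in $\Sigma|a$ a tethered block $(t,R_0)$ and two blocks $B_1,B_2$ with arcs to $a_-$, all disjoint and of genus $n$. The blocks $B_1$ and $B_2$ define large subsurfaces $F$ and $F'$, both containing $(t,R_0)$. By van Kampen's theorem, $K(F)$ and $K(F')$ generate $K_a$, so the range of $p_a$ is the intersection of the ranges of $q_F$ and $q_{F'}$. By Step~2 and \eqref{equpper}, both have normalized codimension $o(1)$ in the range of $q_{(t,R_0)}$. The same is then true of their intersection, and so $\tau(p_a)\ge z-o(1)$.
\end{proof}

\section{Representations of exponential dimension}

\subsection{Existence of the vacuum}\label{secentropy}

We need large families of independent curves. Let $c$ and $y_1$ be curves crossing once. Successive band sums of $y_1$ with curves in $l-1$ further handles give disjoint curves $y_1,\dots,y_l$ with linearly independent homology classes, each crossing $c$ once. We claim that
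\begin{equation}\label{eqfamily}
T_{y_1}(c),\ \dots,\ T_{y_l}(c)\quad\text{are pairwise independent.}
\end{equation}
For disjointness, view the chain $y_i,c,y_j$ as the double cover of three consecutive arcs between four points on a line. The two outer half twists move the middle arc to opposite sides of the line. Moreover, the homology classes of any two of the curves \eqref{eqfamily} are linearly independent, which proves the claim.

\begin{proposition}\label{propz}
Let $C>1$. If $k$ is sufficiently large, every representation $W$ of $\Gamma_k$ with $\dim W\le C^k$ satisfies $z(W)\ge1/(5C^{10})$.
\end{proposition}

\begin{proof}
Let $c_1,\dots,c_{2k}$ be a chain of curves filling $\Sigma_k$. Let $F_i$ be a regular neighborhood of the first $i$ of them, and let $M_i\subset\End(W)$ be the algebra generated by $\Gamma(F_i)$. For a simple $M_i$-module $U$, denote by $t_U$ the trace of a corresponding minimal projection. Let $\Phi_i$ be the central element of $M_i$ that acts on $U$ by $\log(\dim U/t_U)$. The $\Phi_i$ commute and satisfy
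\[
0\le\Phi_1\le\Phi_2\le\dots\le2k\log C\ .
\]
So there is an $i$ between $k/2$ and $k$ with $\tau(\Phi_{i+1}-\Phi_i)\le5\log C$. Let $f\in M_i'\cap M_{i+1}$ be the spectral projection on which $\Phi_{i+1}-\Phi_i\le10\log C$. Then $\tau(f)\ge1/2$.

Let $\mathsf E$ be the trace-preserving conditional expectation of $\End(W)$ onto $M_i$, and let $e$ be the projection of $L^2(M_{i+1})$ onto $L^2(M_i)$. The algebra of right $M_i$-linear operators on $L^2(M_{i+1})$ carries the trace determined by $\Tr(xey)=\tau(xy)$, see \cite{Jon}. Let $\Pi$ be right multiplication by $f$. For every unitary $u\in M_{i+1}$ we have $\Tr(\Pi ueu^*)=\tau(f)$. A simple $M_{i+1}$-module $U'$ containing $U$ with multiplicity $\nu$ contributes $\nu\,t_U\dim U'$ to $\Tr(1)$ and $\nu\,t_{U'}\dim U$ to $\tau(1)$. Summing over the pairs $(U,U')$ selected by $f$ gives
\[
\Tr(\Pi)=\tau\bigl(f\exp(\Phi_{i+1}-\Phi_i)\bigr)\le C^{10}\ .
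\]

Put $T=T_{c_{i+1}}$ and $\eta=\|\mathsf E(T)\|_2$, and let $u_s=T_{c_s}\cdots T_{c_{i+1}}$ for $1\le s\le i+1$. By the braid relations, $u_s^{-1}u_{s'}\in\Gamma(F_i)\,T^{\pm1}\,\Gamma(F_i)$ for $s\ne s'$. The Cauchy-Schwarz inequality for $\Pi$ and $\sum_su_seu_s^*$ gives
\[
\frac{(i+1)^2}{4}\le C^{10}\sum_{s,s'}\|\mathsf E(u_s^{-1}u_{s'})\|_2^2\le C^{10}\bigl(i+1+(i+1)^2\eta^2\bigr)\ .
\]
Hence $\eta^2\ge1/(4C^{10})-2/k$.

Finally, we apply \eqref{eqfamily} to $c=c_{i+1}$ and $y_1=c_{i+2}$, with $l\ge k/3$ curves $y_s$ outside $F_i$. The twists $T_{y_s}$ commute with $M_i$, so the conjugates $T_{y_s}TT_{y_s}^{-1}$ all have conditional expectation $\mathsf E(T)$. The same holds for their mean, and \eqref{eqmean} gives $\eta^2\le z(W)+6/k$.
\end{proof}

\subsection{Reservoirs}\label{secres}

From here to the proof of Theorem~\ref{thmmain} we fix $C>1$, a representation $V$ of $\Gamma_g$ with $\dim V\le C^g$, and an irreducible constituent $U$ of its restriction to $\Gamma_{\lfloor g/12\rfloor}$. The genus $g$ is large in terms of $C$, and $o(1)$ refers to $g\to\infty$, uniformly in $V$ and $U$.

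For $\lfloor g/12\rfloor\le j\le g$, let $d_j$ be the largest dimension of an irreducible $\Gamma_j$-subrepresentation of $V$ that contains a copy of $U$. Put $\Lambda=C^{200}$ and choose $k$ to maximize $d_k\Lambda^{-k}$. Then
\begin{equation}\label{eqk}
\lfloor g/12\rfloor\le k\le\frac g{12}+\frac g{200}\qquad\text{and}\qquad d_{k+h}\le\Lambda^hd_k\quad\text{for }0\le h\le g-k\ .
\end{equation}
Let $W$ be an irreducible $\Gamma_k$-subrepresentation that contains $U$ and has dimension $d_k$. We call $R:=\Sigma_k$ the \emph{reservoir} and denote by $E\subset V$ the $W$-isotypic component for $\Gamma(R)$. With $L=g-k$ we write
\[
\Sigma_g=R\bs X_1\bs\dots\bs X_L\ ,
\]
where the $X_i$ are copies of one handle. Let $a_i\subset X_i$ be the copies of one oriented curve. The space $E$ is preserved by $\Gamma(\Sigma_g\setminus R)$ and by the vacuum projections of all curves outside $R$.

The choice of $k$ is used as follows. Fix $h$ and decompose $V$ into irreducible $\Gamma_{k+h}$-subrepresentations $W'$. If $e\in\End(W')$ is the projection onto a copy of $W$, then $W'$ contains $U$, so \eqref{eqk} gives
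\begin{equation}\label{eqheavy}
\tau_{W'}(e)\ge\Lambda^{-h}\ .
\end{equation}

\begin{proposition}\label{propexact}
Let $a$ be an oriented curve outside $R$ and let $t$ be any tether from $a_+$ to $R$. Then $p_a=q_{(t,R)}$ on $E$. If $x$ is an oriented curve disjoint from $a\cup t\cup R$, then $p_a$ and $p_x$ commute on $E$.
\end{proposition}

\begin{proof}
All pairs $(a,t)$ are equivalent under $\Gamma(\Sigma_g\setminus R)$, so we may assume $a=a_1$ and $t\subset\Sigma_{k+1}$. Let $p'$ be the vacuum projection of $a$ for the surface $\Sigma_{k+2}$. The projection $q_{(t,R)}-p'$ lies in the algebra generated by $\Gamma_{k+2}$ and commutes with $\Gamma(R)$. By Theorem~\ref{thmvac}~(b) it has trace $o(1)$ in each $W'$. By \eqref{eqheavy} it vanishes on $E$.

So a vector in $q_{(t,R)}E$ is fixed by the pushes of $a_+$ within $R\bs X_1\bs X_2$. A braid of the handles $X_2,\dots,X_L$ preserves $q_{(t,R)}E$, so the same holds with any $X_i$, $i\ge2$, in place of $X_2$. These pushes generate $K_a$. For the second assertion, note that $K((t,R))$ preserves $x$, so $q_{(t,R)}$ commutes with $p_x$.
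\end{proof}

From now on all vacuum projections are restricted to $E$. By Proposition~\ref{propexact} they may be computed in any $\Sigma_{k+h}$ that contains the curve.

Since $\dim W\le C^{13k}$, Proposition~\ref{propz} gives $z(W)\ge c_0:=1/(5C^{130})$. We put
\[
N:=\lceil2/c_0\rceil\ .
\]
Picture the feet of the $a_i$ in two rows, with the $a_{i,-}$ in the front row. For $0\le i<j$ let $w_{ij}\subset X_{i+1}\bs\dots\bs X_j$ be the curve surrounding $a_{i+1,-},\dots,a_{j,-}$, oriented so that these feet lie on its right.

\begin{proposition}\label{propfull}\leavevmode
\begin{enumerate}[label={\normalfont(\alph*)}]
\item If $a$ and $b$ are curves outside $R$ crossing once, then $p_aT_bp_a$ is invertible on $p_aE$.
\item The operator $\sum_{1\le i<j\le N}p_{w_{ij}}$ is invertible on $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose disjoint blocks $R_1,R_2\subset R$ of genus $l=\lfloor k/2\rfloor$. Let $\chi$ be the mean of the twists about $l$ pairwise independent curves in $R_2$. For $e$ as in \eqref{eqheavy}, formula \eqref{eqmean} applied to $W$ gives
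\begin{equation}\label{eqchi}
\|\chi e\|_2^2\ge c_0\,\tau(e)\ .
\end{equation}
Let $c$ be a curve that passes through $R_1$ and avoids $R_2$. By \eqref{eqfamily}, its $\Gamma(R_1)$-orbit contains $l$ pairwise independent curves, and these are independent of the curves in $R_2$. Applying $\Av_{R_1}$ to \eqref{eqtwomeans}, we obtain in every representation
\begin{equation}\label{eqtwistav}
\|\Av_{R_1}T_c-\chi\|_2\le2/\sqrt l\ .
\end{equation}

(a) We may assume $a,b\subset X_1$, and we work in an irreducible $\Gamma_{k+1}$-subrepresentation $W'$. The group $K_a$ is transitive on the curves crossing $a$ once: such a curve is an arc from $a_-$ to $a_+$, along which the capped foot can be retracted. So $\kappa=p_aT_bp_a$ does not change if we replace $b$ by a curve $c$ as in \eqref{eqtwistav} that crosses $a$ once. As $\kappa$ and $p_a$ commute with $\Gamma(R)$, we get $\|\kappa-\chi p_a\|_2=o(1)$. If $\kappa e=0$ for some $e\le p_a$ as in \eqref{eqheavy}, then $\|\chi e\|_2=o(1)$. This contradicts \eqref{eqheavy} and \eqref{eqchi}.

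(b) We work in an irreducible $\Gamma_{k+N}$-subrepresentation $W'$. For $1\le i\le N$ let $c_i$ be the band sum of $w_{0i}$ with a fixed curve in $R_1$, along a fixed arc avoiding $R_2$. For $i<j$ the curves $c_i$ and $c_j$ bound a pair of pants with the left side of $w_{ij}$. So $T_{c_i}^{-1}T_{c_j}$ and its inverse are pushes of the foot $(w_{ij})_+$ along loops passing through $R_1$. Put $S=\sum_iT_{c_i}$. By Theorem~\ref{thmvac}~(c) and \eqref{eqtwistav},
\[
\Av_{R_1}(S^*S)=N+2\sum_{i<j}p_{w_{ij}}+o(1)\qquad\text{and}\qquad\Av_{R_1}(S)=N\chi+o(1)
\]
in $\|\cdot\|_2$. The Kadison-Schwarz inequality says that $\Av_{R_1}(S^*S)\ge\Av_{R_1}(S)^*\Av_{R_1}(S)$. If all $p_{w_{ij}}$ annihilated some $e$ as in \eqref{eqheavy}, we would obtain from \eqref{eqchi} that
\[
N\tau(e)\ge N^2c_0\,\tau(e)-o(1)\ge2N\tau(e)-o(1)\ ,
\]
contrary to \eqref{eqheavy}.
\end{proof}

For an interval $I\subset\{1,\dots,L\}$, let $X_I$ be the boundary connected sum of the $X_i$ with $i\in I$. Let $A_I\subset\End(E)$ be the $*$-algebra generated by $\Gamma(X_I)$ and by the vacuum projections of the curves in $X_I$. We abbreviate $A_n=A_{[1,n]}$ and $p_i=p_{a_i}$. By Proposition~\ref{propexact}, the algebras of disjoint intervals commute. All vacuum projections in $A_I$ are conjugate, so Proposition~\ref{propfull}~(b) implies
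\begin{equation}\label{eqfull}
1\in A_I\,p_i\,A_I\qquad\text{whenever } i\in I\text{ and }|I|\ge N\ ,
\end{equation}
where the product denotes the linear span. In particular, if $p_{j+1}\cdots p_L\ne0$ and $j\ge N$, then $p_jp_{j+1}\cdots p_L\ne0$. By downward induction,
\begin{equation}\label{eqcond}
p_N\,p_{N+1}\cdots p_L\ne0\ .
\end{equation}

\subsection{Copying the reservoir}\label{secclone}

We now have good control over the handles outside $R$, but $U$ lives inside $R$. The next result moves it out.

\begin{proposition}\label{propclone}
The representation $W$ occurs in $E$, regarded as a representation of $\Gamma(X_{[1,k]})\cong\Gamma_k$.
\end{proposition}

\begin{proof}
Let $G$ be a trivalent spine of $R$. It has $4k-2$ vertices and $6k-3$ edges. We push it off itself within $R$ as follows. Each vertex is moved into one of the three adjacent sectors, which creates one crossing with $G$. Each edge follows the old edge and changes sides at most once. The resulting spine $G'$ meets $G$ in $m\le10k$ transverse points. At each of them, at least one of the four quadrants is adjacent to $\partial R$. So we can join the crossings to $m$ distinct handles $X_i$ with $i\ge N$ by disjoint arcs whose interiors avoid $G\cup G'$. There are enough handles, since $11k+N\le g$ by \eqref{eqk}. Below, $i$ runs over the indices of these handles.

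Let $Q$ be a regular neighborhood of one crossing, its arc and its handle $X_i$. It is a one-holed torus, which $G$ and $G'$ meet in boundary-parallel arcs $\alpha_0$ and $\beta_0$. Since their endpoints are interleaved, there are \emph{disjoint} arcs $\alpha$ and $\beta$ with the same endpoints that cut $Q$ into a disc. Let $a$ and $b$ be the curves in $Q$ disjoint from $\alpha$ and $\beta$, respectively. They cross once, and we may isotope the whole configuration $a,b,\alpha,\beta$ so that $a,b\subset X_i$.

The surface $Q|a$ is a disc with two holes. The arc $\alpha$ separates the holes, whereas $\alpha_0$ has both on the same side. Hence, for one of the two orientations of $a$, the arcs $\alpha$ and $\alpha_0$ become isotopic after capping $a_+$. In the same way we orient $b$ so that $\beta$ and $\beta_0$ become isotopic after capping $b_+$. After applying an element of $\Gamma(X_i)$, which fixes $\alpha_0$ and $\beta_0$, we may assume $a=a_i$. We write $b_i=b$.

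Replacing $\alpha_0,\beta_0$ by $\alpha,\beta$ at every crossing turns $G$ and $G'$ into disjoint graphs. By (P3) these are $\varphi(G)$ and $\varphi'(G')$, where $\varphi$ lies in the group generated by the $K_{a_i}$ and $\varphi'$ in the group generated by the $K_{b_i}$. Thus the blocks $\varphi(R)$ and $\varphi'(R)$ are disjoint up to isotopy. Their $W$-isotypic components are $\varphi E$ and $\varphi'E$, so the projections onto these two subspaces commute.

Let $P=\prod_ip_i$ and $E_0=PE$, which is non-zero by \eqref{eqcond}. Let $s_i=(T_{a_i}T_{b_i}T_{a_i})^{\pm1}$, with the sign for which $s_i(a_i)=b_i$ as oriented curves, and put $s=\prod_is_i$. Then $\varphi$ fixes $E_0$ pointwise and $\varphi'$ fixes $sE_0\subset E$ pointwise. Hence
\[
E_0\subset\varphi E\qquad\text{and}\qquad sE_0\subset\varphi'E\ .
\]
Since $T_{a_i}p_i=p_i$, we have $PsP=\prod_ip_iT_{b_i}^{\pm1}p_i$. This is invertible on $E_0$ by Proposition~\ref{propfull}~(a). So $\varphi E$ and $\varphi'E$ are not orthogonal. As their projections commute, they intersect non-trivially.

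It follows that $E$ contains $W$ as a representation of the block $\varphi^{-1}\varphi'(R)$, which is disjoint from $R$. An element of $\Gamma(\Sigma_g\setminus R)$ carries this block to $X_{[1,k]}$.
\end{proof}

\section{The fusion category}\label{seccat}

\subsection{The local algebras}

We picture the handles $X_i$ in a row, each joined by a tether to a base point $*$ on the boundary below them. Let $\sigma_i$ be the braid exchanging $X_i$ and $X_{i+1}$, with the sign for which it carries the tethered handle $X_i$ to the tethered handle $X_{i+1}$. Conjugation by braids identifies $A_m$ with $A_{[n+1,n+m]}$. This defines associative $*$-homomorphisms $\otimes:A_n\otimes A_m\to A_{n+m}$, for which the braids $c_{n,m}\in\Gamma_{n+m}$ are natural. We write $p=p_1\in A_1$. The following topological lemma will show that vacuum handles are interchangeable.

\begin{lemma}\label{lemmove}
In $\Gamma_4$, the subgroup $\mathcal K$ generated by $K_{a_1},\dots,K_{a_4}$ contains an element that agrees with $\sigma_1$ on the tethered handle $X_1$.
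\end{lemma}

\begin{proof}
Extend the tether of $X_i$ to an arc $t_i$ from $*$ to $a_{i,-}$, in the same way for all $i$. Consider simple loops that run along $t_i$, cross $a_i$ and return to $*$ without meeting $a_i$ again. Call such a loop \emph{left} or \emph{right} according to whether $t_i$ is its left or its right end at $*$. By pushing $a_{i,+}$ along the returning part, we see that $K_{a_i}$ is transitive on the left loops and on the right loops. Let $\beta_i$ be the copies of a left loop inside the tethered handle. The tethered handle $X_i$ is a regular neighborhood of $a_i\cup\beta_i$. It therefore suffices to carry the pair $(a_1,t_1)$ to $(a_2,t_2)$ by an element of $\mathcal K$.

For $i=1,2$ consider the loop in $\Sigma_3$ that runs along $t_i$, crosses $a_i$, goes from $a_{i,+}$ to $a_{3,+}$, crosses $a_3$ and returns along $t_3$. It is a left loop for $a_i$, and its inverse is a right loop for $a_3$. Hence some element of $\mathcal K$ supported in $\Sigma_3$ carries $\beta_1$ to $\beta_2$. Let $\tilde t_i$ be the embedded arc that follows first $\beta_i$ and then $t_4$. The same element carries $(a_4,\tilde t_1)$ to $(a_4,\tilde t_2)$.

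It remains to carry $(a_4,\tilde t_i)$ to $(a_i,t_i)$. The part of $\tilde t_i$ beyond $a_i$ joins $a_{i,+}$ to $a_{4,-}$. A neighborhood of this part and of the two feet is a pair of pants $\Pi$. Let $a'$ be its third boundary curve, oriented so that $\Pi$ lies on its left. After capping $a_{i,+}$, the oriented curves $a'$ and $a_4$ are isotopic. By (P3), $K_{a'}$ is conjugate to $K_{a_4}$ under $K_{a_i}$, and so $K_{a'}\subset\mathcal K$. If instead we cap $a'_+$, then $\Pi$ becomes an annulus, and sliding $a_4$ across it is an isotopy from $(a_4,\tilde t_i)$ to $(a_i,t_i)$. We conclude by (P3).
\end{proof}

\begin{proposition}\label{propalg}
Put $r=N!$. The following statements hold as long as at most $L-2N$ handles are involved.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item The map $x\mapsto x\otimes p$ is injective on $A_n$.
\item For $n\ge2N$ we have $p_{n+1}A_{n+1}p_{n+1}=A_n\otimes p$.
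\item The double braiding $c_{1,r}c_{r,1}$ is the identity on the range of $p^{\otimes r}\otimes1$, and $c_{r,r}$ is the identity on the range of $p^{\otimes2r}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) follows from \eqref{eqfull} for the interval $[n+1,n+N]$, whose algebra commutes with $A_n$.

(b) For $x\in A_{N+1}$ and $j>N$, let $x_j$ be the conjugate of $x$ by $\sigma_{j-1}\cdots\sigma_{N+1}$, and put $y_j=p_jx_jp_j$. This braid moves the handle $N+1$ to position $j$, so $y_j$ commutes with $A_{[N+1,j-1]}$. We apply Lemma~\ref{lemmove} to the handles $N+1,\dots,N+4$. It provides an element that conjugates $x_{N+1}$ to $x_{N+2}$ and is the identity on the range of $P=p_{N+1}\cdots p_{N+4}$. Hence $Px_{N+1}P=Px_{N+2}P$. Cancelling the last two projections by (a) and conjugating by $\sigma_{j-1}\cdots\sigma_{N+2}$, we obtain
\begin{equation}\label{eqswap}
y_{N+1}\,p_j=y_j\,p_{N+1}\qquad\text{for }j\ge N+2\ .
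\end{equation}
By \eqref{eqfull} we can write $1=\sum_\alpha u_\alpha p_{N+1}v_\alpha$ in $A_{[N+1,2N]}$. For $n\ge2N$ this gives
\[
y_{n+1}=\sum_\alpha u_\alpha\,y_{n+1}p_{N+1}\,v_\alpha=\Bigl(\sum_\alpha u_\alpha\,y_{N+1}\,v_\alpha\Bigr)p_{n+1}\in A_n\otimes p\ .
\]
Put $J=[n-N+1,n+1]$. Every element of $A_J$ is conjugate to some $x_{n+1}$ by a braid in $\Gamma_n$. Hence $p_{n+1}A_Jp_{n+1}\subset A_n\otimes p$.

Now write $1=\sum_\alpha u'_\alpha p_{n+1}v'_\alpha$ in $A_{[n-N+2,n+1]}$. The algebra $A_{n+1}$ is generated by $A_J$ and $A_{n-N+1}$, and the latter commutes with $u'_\alpha$, $v'_\alpha$ and $p_{n+1}$. Insert this decomposition of $1$ between all letters of a word in these generators. This shows that $p_{n+1}A_{n+1}p_{n+1}$ is generated by $p_{n+1}A_Jp_{n+1}$ and $A_{n-N+1}\,p_{n+1}$, which proves (b).

(c) For $x=\sigma_Np_Np_{N+1}$ and $j=N+2$, equation \eqref{eqswap} says that $\sigma_N$ and $\sigma_{N+1}$ commute on the range of $p_Np_{N+1}p_{N+2}$. By the braid relation they are equal there. Consequently, on the range of any $p^{\otimes l}$, the braids $\sigma_1,\dots,\sigma_{l-1}$ act by one and the same operator $\zeta$.

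Let $x\in p^{\otimes l}A_lp^{\otimes l}$. The element $x\otimes p^{\otimes(m+2)}$ commutes with the last $\sigma_i$, hence with all of them. Naturality of the braiding and (a) give
\begin{equation}\label{eqcentral}
x\otimes p^{\otimes m}=p^{\otimes m}\otimes x\ .
\end{equation}

By Proposition~\ref{propexact}, the $p_i$ commute with the vacuum projections of the curves $w_{jl}$. So $\pi_d=p^{\otimes d}\,p_{w_{0d}}$ is a projection in $A_d$. After capping $a_{1,+},\dots,a_{d,+}$, the curve $w_{0d}$ is isotopic to the boundary of $X_{[1,d]}$. The double braiding $c_{1,d}c_{d,1}$ pushes this block around the next handle. It therefore agrees with an element of $K_{w_{0d}}$ up to pushes of $a_{1,+},\dots,a_{d,+}$, and so it is the identity on the range of $\pi_d\otimes1$.

For $1\le d<N$ we have $\pi_d\otimes p^{\otimes(r-d)}=\pi_d^{\otimes r/d}$ by \eqref{eqcentral}. By Proposition~\ref{propfull}~(b) and \eqref{eqcentral}, the ranges of these projections span the range of $p^{\otimes r}$. This proves the first assertion of (c). It implies $\zeta^{2r}=1$. As $r$ is even, $c_{r,r}=\zeta^{r^2}=1$ on the range of $p^{\otimes 2r}$.
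\end{proof}

\subsection{Construction of the model}

\begin{theorem}\label{thmmain}
For every $C>1$ there are numbers $g_0$ and $D$ and a finite list of unitary braided fusion categories with the following property. Let $V$ be a unitary representation of $\Gamma_g$ with $g\ge g_0$ and $\dim V\le C^g$, and let $n\le g/12$. Then every irreducible constituent of $V|_{\Gamma_n}$ occurs in a fusion model whose category is on the list and which has $d(H)\le D$.
\end{theorem}

\begin{proof}
If a representation occurs in a model, then so do the constituents of its restrictions to smaller genus. It therefore suffices to treat the representation $W\supset U$ of Section~\ref{secres}.

\emph{A truncated category.} We make $p^{\otimes r}$ isomorphic to the unit, as in the modularization of \cite{Bru}. Take objects $H^n$ for $0\le n\le L/2$. We set $\Hom(H^n,H^m)=0$ unless $n\equiv m \bmod r$, and in that case
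\[
\Hom(H^n,H^m):=(1_m\otimes p^{\otimes(l-m)})\,A_l\,(1_n\otimes p^{\otimes(l-n)})\ ,\qquad l\equiv n\bmod r\ ,\quad l\ge n,m,2N\ .
\]
By Proposition~\ref{propalg}~(a) and (b), the maps $x\mapsto x\otimes p^{\otimes r}$ identify these spaces for different $l$. We obtain a $C^*$-category with finite-dimensional morphism spaces, and $A_n$ embeds in $\End(H^n)$.

The tensor product of two morphisms is formed in $A_{l+l'}$, after which the added factors $p$ are braided to the right end. These factors come in groups $p^{\otimes r}$. By Proposition~\ref{propalg}~(c), such a group may pass over or under any strand with the same result, and exchanging two groups has no effect. Hence the tensor product is independent of $l$ and $l'$, functorial and associative, and the $c_{n,m}$ are natural. So we have all the structure of a strict braided $C^*$-tensor category, as long as the total length is at most $L/2$. We add finite direct sums and images of projections, and we let $K\subset H$ be the image of $p$. Then $K^{\otimes r}\cong\mathbf 1$.

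\emph{Removing the truncation.} For $n\ge N$, the object $H^n$ is a summand of a multiple of $H^{n-1}\otimes K$ by \eqref{eqfull}. Applying this $r$ times shows that, for $n\ge n_1:=N+r$, it is a summand of a multiple of $H^{n-r}$. So the truncated category is equivalent to its full subcategory $\cB$ on the summands of sums of the $H^n$ with $n<n_1$. The category $\cB$ is semisimple with finitely many simple objects.

We transport the tensor product and the braiding to $\cB$ along a unitary equivalence. The associator, the pentagon and the hexagons involve at most four factors, and $4n_1\le L/2$ for large $g$. So $\cB$ is a braided $C^*$-tensor category. The inclusion of $\cB$ respects tensor products wherever they are defined. For $n\le k$, it therefore gives embeddings
\begin{equation}\label{eqemb}
A_n\hookrightarrow\End_\cB(H^{\otimes n})
\end{equation}
that are compatible with tensor products and braidings. In particular we have homomorphisms $\rho_n$ for $n\le k$.

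\emph{All genera.} Let $b_i\subset X_i$ be the copies of a curve crossing $a_i$ once. Let $c_i\subset X_i\bs X_{i+1}$ be the copies of the standard band sum of $b_i$ and $b_{i+1}$, so that
\[
b_1,\ a_1,\ c_1,\ a_2,\ c_2,\ \dots,\ a_n
\]
is a chain. By Wajnryb's theorem \cite{Waj}, see also \cite[Theorem~5.3]{FM}, the group $\Gamma_n$ is generated by the twists about this chain and about $b_2$. The defining relations are the braid relations, the commutation of disjoint twists, and two relations supported in $\Sigma_3$. Each generator is supported in two adjacent handles, so for arbitrary $n$ we can define $\rho_n$ on it in the form $1\otimes\rho_2(\cdot)\otimes1$. Each relation either takes place in three adjacent handles, where it holds by \eqref{eqemb}, or says that operators on different tensor factors commute. Hence $\rho_n$ is well defined.

The twist $T_{b_{i+2}}$ is a word in $T_{b_i}$, $T_{b_{i+1}}$ and the twists about $a_i,c_i,a_{i+1},c_{i+1},a_{i+2}$, and the word does not depend on $i$. By induction, $\rho_n(T_{b_i})$ is $\rho_1(T_{b_1})$ acting in the $i$-th factor. The identity $\rho_{n+m}(f\bs f')=\rho_n(f)\otimes\rho_m(f')$ now holds on generators, and hence in general.

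\emph{Simple unit.} By Proposition~\ref{propclone} and \eqref{eqemb}, the representation $W$ occurs in $\Hom(Y,H^{\otimes k})$ for some simple object $Y$. Since $\cB$ is braided, the minimal projections of $\End(\mathbf 1)$ decompose it into a direct sum of braided categories with simple unit. We replace $\cB$ by the summand containing $Y$. In it, $K$ is invertible and hence simple.

\emph{Duals.} By Proposition~\ref{propfull}~(a) we have $p\,T_{b_1}p=\kappa\,p$ for a non-zero scalar $\kappa$. If $a$ and $b$ cross once, then $p_b$ is the conjugate of $p_a$ by $(T_aT_bT_a)^{\pm1}$, and so $p_ap_bp_a=|\kappa|^2p_a$. The vacuum projections $e_1,\dots,e_5$ of the chain $a_1,c_1,a_2,c_2,a_3$ therefore satisfy the Temperley-Lieb relations
\[
e_ie_{i\pm1}e_i=|\kappa|^2e_i\ ,\qquad e_ie_j=e_je_i\quad\text{for }|i-j|\ge2\ .
\]
Consider $u=e_2e_1e_3:K\otimes K\to H\otimes H$ and
\[
v=(1\otimes u^*)(u\otimes1)=e_3e_5e_4e_2e_1e_3\ :\ K\otimes K\otimes H\longrightarrow H\otimes K\otimes K\ .
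\]
The relations give $vv^*=|\kappa|^8e_3e_5$. As the source and target of $v$ are isomorphic, $v$ is invertible.

Put $H'=H\otimes K^{-1}\otimes K^{-1}$. From $u$, $u^*$ and the braiding we obtain morphisms $\mathbf 1\to H\otimes H'$ and $H'\otimes H\to\mathbf 1$. Their zigzag composite on $H$ is $v\otimes1$ up to isomorphisms, so it is invertible, and after modifying one of the two morphisms it is the identity. The other zigzag composite is then an idempotent of $H'$ whose image is a dual of $H$; this last argument is that of \cite{BDSV} and \cite[Section~4.2]{SW}. Since $\cB$ is braided and generated by $H$, all objects have duals. So $\cB$ is a unitary braided fusion category.

\emph{Bounds.} In $\End(H^{\otimes N})$, the projections $p_{w_{ij}}$ are conjugate to $p\otimes1$, so each has normalized categorical trace $1/d(H)$. There are fewer than $N^2$ of them and their sum is invertible. Hence $d(H)\le D:=N^2$. Every simple object is a summand of some $H^{\otimes n}$ with $n<n_1$, so the global dimension of $\cB$ is at most $\sum_{n<n_1}D^{2n}$. This bound depends only on $C$. It leaves finitely many fusion rings, and by Ocneanu rigidity \cite{ENO} each of them has finitely many braided categorifications.
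\end{proof}

\subsection{Applications}\label{secappl}

\begin{corollary}\label{corchar}
For an irreducible representation $U$ of $\Gamma_n$ the following are equivalent:
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $U$ occurs in a fusion model.
\item There is a $C$ such that, for infinitely many $g$, the representation $U$ occurs in the restriction of a unitary representation of $\Gamma_g$ of dimension at most $C^g$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thmmain} shows that (b) implies (a). Conversely, the sum of the spaces $\Hom(Y,H^{\otimes g})$ over the simple objects $Y$ has dimension at most $d(H)^g$. Its restriction to $\Gamma_n$ contains $\Hom(Y',H^{\otimes n})$ for every simple $Y'$.
\end{proof}

\begin{corollary}\label{corvafa}
For every $C>1$ there is an integer $M\ge1$ such that $T_c^M=1$ for every non-separating curve $c$, in every unitary representation of $\Gamma_g$ with $g\ge3$ and dimension at most $C^g$.
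\end{corollary}

\begin{proof}
For $g\ge\max(g_0,36)$, Theorem~\ref{thmmain} shows that all irreducible constituents of the restriction to $\Gamma_3$ have dimension at most $D^3$. For smaller $g$ their dimension is bounded as well. In every finite-dimensional complex representation of $\Gamma_3$, unitary or not, the eigenvalues of a Dehn twist are roots of unity \cite{AS}. So the characteristic polynomial of $T_c$ is a regular map on the variety $\Hom(\Gamma_3,\mathrm{GL}_d(\mathbb C))$ with countably many values, hence with finitely many. Only finitely many eigenvalues can therefore occur.
\end{proof}

It remains to relate fusion models to 3-manifolds. For a fusion model and $f\in\Gamma_n$, the normalized categorical trace of $\rho_n(f)$ is
\begin{equation}\label{eqtrace}
\tau(f)=d(H)^{-n}\sum_{Y\text{ simple}}d(Y)\,\Tr\bigl(f\,\big|\,\Hom(Y,H^{\otimes n})\bigr)\ .
\end{equation}
It is compatible with the inclusions $\Gamma_n\subset\Gamma_{n+1}$ and multiplicative on disjoint blocks. Every irreducible representation occurring in the model contributes to it with a positive coefficient. Let $\chi$ be the value of $\tau$ on a non-separating Dehn twist. Given an open book with page $F$ and monodromy $f$, we embed $F$ in some $\Sigma_n$ with connected complement. All such embeddings are equivalent for large $n$, so $\tau(f)$ is well defined.

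\begin{proposition}\label{propinv}
In every fusion model we have $\chi\ne0$, and
\[
Z(F,f):=\chi^{-b_1(F)}\,\tau(f)
\]
is an invariant of the closed contact 3-manifold defined by the open book $(F,f)$. It is multiplicative under connected sum. Its absolute value depends only on the oriented 3-manifold and its $\mathrm{Spin}^c$ structure.
\end{proposition}

\begin{proof}
For independent curves we have $\tau(T_xT_y^{-1})=|\chi|^2$. By \eqref{eqtrace}, $\tau$ is a convex combination of normalized characters of dimension at most $d(H)^n$, so $\chi\ne0$ by Proposition~\ref{propz}. Moreover, the mean $\mu$ of the twists about $l$ pairwise independent curves satisfies $\|\mu-\chi\|_2^2=(1-|\chi|^2)/l$.

Let $F'$ be obtained from $F$ by attaching a 1-handle, and let $c\subset F'$ cross the cocore once. Embed $F'$ with connected complement. The cocore closes up in this complement to a curve $y_1$ that avoids $F$ and crosses $c$ once. Construct $y_2,\dots,y_l$ as in \eqref{eqfamily}, also avoiding $F$. The twists $T_{y_i}$ commute with $f$, so $\tau(fT_c)=\tau(f\mu)$ for the mean $\mu$ of the twists about the curves $T_{y_i}(c)$. Letting $l\to\infty$ gives
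\[
\tau(fT_c)=\chi\,\tau(f)\qquad\text{and likewise}\qquad\tau(fT_c^{-1})=\overline\chi\,\tau(f)\ .
\]
Thus $Z$ is invariant under positive stabilization, and $|Z|$ under stabilizations of both signs. Open books supporting the same contact structure have a common positive stabilization \cite{Gir}. Open books whose plane fields define the same $\mathrm{Spin}^c$ structure have a common stabilization if both signs are allowed \cite{GG}. Multiplicativity follows from that of $\tau$.
\end{proof}

\begin{example}[Twisted sectors]
Let $G$ be a finite group. Suppose we are given Hilbert spaces $V_\varphi$ of dimension at most $C^g$, indexed by the homomorphisms $\varphi:\pi_1(\Sigma_g)\to G$, together with a unitary lift to these spaces of the action of $\Gamma_g$ on the homomorphisms. A unitary $G$-equivariant field theory provides such data in each genus, but here no gluing law is assumed. The sum over twisted sectors $\bigoplus_\varphi V_\varphi$, which is the first half of the orbifold construction of \cite{SW}, has dimension at most $(C|G|^2)^g$. So Theorem~\ref{thmmain} applies to it, with a list of categories that depends only on $C$ and $|G|$.
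\end{example}

\begin{remark}
Theories with a framing anomaly give projective representations. If $V$ is a projective unitary representation of dimension at most $C^g$, then Theorem~\ref{thmmain} applies to the linear representation $\End(V)$, with $C^2$ in place of $C$. In particular, Corollary~\ref{corvafa} bounds the projective order of non-separating Dehn twists on $V$.
\end{remark}

\end{document}
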